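\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Eis}{Eis}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
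\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ab}{{\rm ab}}

\title{Motivic Galois groups of punctured elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The fibre of the universal elliptic KZB connection at an elliptic curve $E$ has a motivic Galois group, which is contained in the group of the whole family. We compare the two groups, up to a one-dimensional factor recording the choice of a tangent vector. For the once-punctured curve with independent base points, their unipotent radicals agree for every $E$ over a number field, other than the thirteen curves with complex multiplication and rational $j$-invariant. Without complex multiplication, the Mumford--Tate group is already generic, and every algebraic relation among the corresponding motivic values of multiple elliptic polylogarithms is the specialisation of a functional equation.

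In level $N$, for $E$ without complex multiplication, we prove that the group is generic as soon as the Galois representation on $E[N]$ is surjective, and that in general the number of missing generators is bounded independently of $N$. In particular, modular units and Eisenstein symbols of all weights and levels acquire only finitely many independent relations at $E$. The main tool is a non-vanishing theorem for real-analytic Eisenstein series which is uniform in the weight and in the level.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper proves open image theorems for the unipotent fundamental groups of individual punctured elliptic curves. Fonseca and Matthes \cite{FM} constructed the universal elliptic Knizhnik--Zamolodchikov--Bernard (KZB) connection algebraically, in every level, with a view to treating special values of multiple elliptic polylogarithms \cite{BL94,BL11} as motivic periods. The basic question about these periods is which algebraic relations they satisfy. Some relations hold identically as the curve varies. We show that, under hypotheses which involve only the curve, its torsion and the base points, there are no others.

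\subsection{Generic and special Galois groups}\label{par:setup}

Let $\M_N$ be the $\Q$-scheme classifying triples $(E,\omega,\alpha)$, where $E$ is an elliptic curve, $\omega$ is a non-zero invariant differential, and $\alpha$ is a basis of $H^1_{\text{\'et}}(E,\Z/N)$. For $n\ge 0$, let $\M_1^{(n)}$ classify tuples $(E,\omega,P_1,\ldots,P_n)$, where the $P_i$ are distinct points of $E\setminus O$. We write $\M$ for any of these smooth connected schemes, and $H$ for the relative $H^1$ of the universal curve.

We work in the Tannakian category $\cH(\M)$ of systems of Betti and de Rham realisations, which is the usual setting for motivic periods \cite{Brown}; see Appendix \ref{app}. An \emph{Eisenstein system} is an object $V$ of $\cH(\M)$ whose weight-graded pieces are direct sums of Tate twists $S^kH(r)$ of symmetric powers of $H$. The main examples are the truncated path spaces
\[
 \Q[\pi_1(E\setminus O;P_i,P_j)]/I^{m+1},\qquad \Q[\pi_1(E\setminus E[N],\partial)]/I^{m+1},
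\]
where $I$ is the augmentation ideal and $\partial$ is the tangent vector at $O$ dual to $\omega$ (see \cite[\S3]{DG}, \cite{HM20,Hopper}). Their connections are the KZB connections. Every universal mixed elliptic motive in the sense of Hain and Matsumoto \cite{HM20} also gives an Eisenstein system. We always assume, as we may, that $H$ is a direct summand of $V$.

Let $t\in\M(\C)$, and let $G$ be the Tannaka group of $V$ for the Betti fibre at $t$. This \emph{generic group} contains the monodromy group of $V$, and it is an extension
\[
 1\longrightarrow U\longrightarrow G\longrightarrow \GL(H_t)\longrightarrow 1
\]
with $U$ unipotent. It also contains the Mumford--Tate group $\MT_t$ of $V_t$. If $t$ is defined over a number field $K\subset\C$, then $V_t$ is an object of $\cH(K)$. We call its Tannaka group $G_t$ the \emph{motivic Galois group} of the fibre, so that
\[
 \MT_t\subset G_t\subset G.
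\]
When $V_t$ is the realisation of a Nori motive, $G_t$ is contained in Nori's Galois group, to which our lower bounds therefore also apply.

Finally, let $L\subset U$ be the algebraic group generated by the monodromy along the loop $\theta\mapsto e^{2\pi i\theta}\omega$. It has dimension at most one, and it is trivial if $V$ does not depend on $\omega$.

\subsection{Level one}

\begin{theorem}\label{thm:one}
Let $V$ be an Eisenstein system on $\M_1^{(n)}$, and let $t=(E,\omega,P_1,\ldots,P_n)$ be a complex point such that the $P_i$ are linearly independent over $\End(E)$.
\begin{enumerate}[(i)]
\item If $E$ has no complex multiplication, then $G$ is generated by $\MT_t$ and $L$.
\item If $t$ is defined over a number field and $j(E)$ is not one of the thirteen rational singular moduli, then the group generated by $G_t$ and $L$ contains $U$.
\end{enumerate}
\end{theorem}

The thirteen exceptions in (ii) cannot be removed (Remark \ref{rmk:thirteen}). Part (i) says, for $n=0$, that the Hodge locus of an Eisenstein system on the moduli stack of elliptic curves consists exactly of the CM points, however many non-abelian layers the system has. For periods, it gives the following lifting theorem.

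\begin{corollary}\label{cor:lifting}
In the situation of Theorem \ref{thm:one}(i), assume that $L$ is trivial and that $t$ is defined over a number field $K$. Let $\Pi(z)\in\GL_m(\C)$ be the period matrix of $V$ near $t$, taken in an algebraic frame over an affine open neighbourhood $\M'$ of $t$. Then every polynomial relation over $K$ between the entries of the motivic period matrix of $V_t$ is the value at $t$ of some $R\in\mathcal{O}(\M'_K\times\GL_m)$ for which $R(z,\Pi(z))$ vanishes identically.
\end{corollary}

This applies to the iterated integrals of any length between the points $P_i$, and to the periods of all universal mixed elliptic motives over the moduli stack of elliptic curves.

\subsection{Arbitrary level}

By Serre's theorem \cite{Serre}, if $E/K$ has no complex multiplication, then the image of $\Gal(\overline K/K)$ in $\GL_2(\Zh)$ is open. In particular, it is surjective modulo every $N$ prime to some fixed integer. Both statements have counterparts for the fundamental group.

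\begin{theorem}\label{thm:N}
Let $E$ be an elliptic curve without complex multiplication over a number field $K$. Let $V$ be an Eisenstein system on $\M_N$, and let $t=(E,\omega,\alpha)\in\M_N(K(E[N]))$.
\begin{enumerate}[(i)]
\item If $\Gal(K(E[N])/K)=\GL_2(\Z/N)$, then $G$ is generated by $G_t$ and $L$.
\item In general, $G$ is generated by $G_t$, $L$, and at most $m$ one-parameter subgroups of $U$, where $m$ depends on $E/K$ but neither on $N$ nor on $V$.
\end{enumerate}
\end{theorem}

The first layer of this result is an elliptic analogue of Bass's theorem on cyclotomic numbers \cite{Bass}. Let $\Eis^0_N=\mathcal{O}(Y(N))^\times\otimes\Q$, where $Y(N)$ is the modular curve over $\Q$. For $k\ge1$, let $\Eis^k_N$ be the image of Beilinson's section of the residue map \cite{Beilinson}, that is, the space of Eisenstein symbols on the $k$th power of the universal curve. These are the classes attached to elliptic polylogarithms at $N$-torsion points.

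\begin{corollary}\label{cor:exotic}
Under the hypothesis of Theorem \ref{thm:N}(i), the specialisation maps
\[
 \Eis^k_N\longrightarrow H^{k+1}_{\rm mot}\big(E^k_{K(E[N])},\Q(k+1)\big),\qquad k\ge0,
\]
are all injective. For any $E/K$ without complex multiplication, the sum over $k$ of the dimensions of their kernels is bounded independently of $N$.
\end{corollary}

Thus `exotic relations', of the kind found numerically by Bloch and Grayson \cite{BG}, span a finite-dimensional space on any such curve, even when all weights and levels are taken together.

\subsection{The analytic input}

The proofs reduce to the non-vanishing of real-analytic Eisenstein series. Write $\tau=x+iy$, and let $\phi$ be a bounded function on primitive pairs of integers with $\phi(-v)=(-1)^k\phi(v)$. Consider
\begin{equation}\label{eq:eab}
 e_{a,b}(\phi,\tau)=\frac12\sum_{\gcd(c,d)=1}\frac{\phi(c,d)}{(c\tau+d)^{a+1}(c\overline\tau+d)^{b+1}},\qquad a+b=k.
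\end{equation}
Individually, these series may have zeros. For $k\ge2$, however, they obey a maximum principle: if $\phi\neq0$ and $|\phi|$ is largest at $(0,1)$, then they have no \emph{common} zero in the standard fundamental domain. Indeed, in the combination $\sum_a\binom ka e_{a,b}$, the term indexed by $\pm(0,1)$ outweighs all the others together. Galois conjugation allows us to move the maximum of $|\phi|$ to $(0,1)$. The weights $k=0,1$ need further averaging, and for $k=0$ there is a true exception at $j=0$.

\subsection{Relation to the literature}

For curves of genus at least three, Hain and Matsumoto \cite{HM05} reduced the analogous $\ell$-adic question to the Galois action on $H^1$ and the non-vanishing of one or two cycle classes, notably that of Ceresa. Lemma \ref{lem:criterion} is the same reduction to the abelianisation of a unipotent radical. In genus one, this abelianisation has infinitely many constituents, and we must show that none of them is lost at a given curve. In level one they were classified in \cite{HM20}, and Proposition \ref{prop:level-one} is a variant of that classification. General Hodge theory \cite{Andre} shows that the Mumford--Tate group is generic at a very general point, but it does not say which points these are.

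The $\ell$-adic counterparts of our classes were introduced by Nakamura \cite{Nakamura}, and Tsunogai \cite{Tsunogai} determined the Galois Lie algebra of a generic once-punctured elliptic curve up to degree twelve. For curves with complex multiplication by a maximal order of class number one, Ishii \cite{Ishii} obtains minimal generators of this Lie algebra, assuming a case of Jannsen's conjecture. These curves are among our thirteen exceptions.

The independence of specialised modular units was studied by Kubert and Lang \cite{KL} for Tate curves, and by Harris \cite{Harris} for curves without complex multiplication. Schappacher and Scholl \cite{SS} computed the boundary of Eisenstein symbols at a place of multiplicative reduction. We use only archimedean places, so that $j(E)$ may be integral. The formula for the regulator of an Eisenstein class is due to Beilinson \cite{Beilinson}. Isolating the largest terms of an Eisenstein series is the method of Rankin and Swinnerton-Dyer \cite{RS}, and the functions used in weights zero and one are the familiar new vectors (cf.\ \cite{Casselman}).

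\subsection{What we do}

In Section \ref{sec:ext}, we describe the extensions of $\Q$ by $S^kH(r)$ over $\M$ and their regulators. Section \ref{sec:analytic} contains the non-vanishing theorems. The results stated above are proved in Section \ref{sec:proofs} and in Appendix \ref{app}, which collects the Tannakian arguments.

We prove nothing about $\ell$-adic realisations, and we do not determine the relations in the generic group itself, which are the subject of conjectures in \cite{HM20}. To pass from motivic periods to complex numbers in Corollary \ref{cor:lifting}, one would need Grothendieck's period conjecture.

\section{Extensions over moduli of elliptic curves}\label{sec:ext}

\subsection{Topological classes}

Throughout, $S=S^kH(r)$ has negative weight. An element $\xi$ of $\Ext^1_{\cH(\M)}(\Q,S)$ has an underlying extension of local systems, with class $[\xi]\in H^1(\M(\C),S)$. We use two standard properties of admissible variations \cite{SZ,Saito}. The class $[\xi]$, and its pullback to any smooth variety, is a Hodge class of type $(0,0)$. By the theorem of the fixed part, the monodromy invariants of a variation form a constant subvariation.

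Let $\Ext_0(S)\subset\Ext^1_{\cH(\M)}(\Q,S)$ be the subspace of extensions with trivial monodromy along the loops $\theta\mapsto e^{2\pi i\theta}\omega$.

\begin{lemma}\label{lem:trivial}
\begin{enumerate}[(i)]
\item If $S\ne\Q(1)$, then every $\xi$ lies in $\Ext_0(S)$.
\item Assume that $[\xi]=0$. If $k>0$, then $\xi=0$. If $k=0$, then the class of the mixed Hodge structure $\xi_z$ is a locally constant function of $z\in\M(\C)$, and $\xi=0$ if this function vanishes.
\end{enumerate}
\end{lemma}

\begin{proof}
Restricting $[\xi]$ to the orbits of $\C^\times$, which acts by scaling $\omega$, gives a flat section of $H^1(\C^\times)\otimes S=S(-1)$ of type $(0,0)$. This proves (i).

Let $[\xi]=0$. If $k>0$, there is a unique flat lift of $1\in\Q$. It is rational, and it has type $(0,0)$ by the theorem of the fixed part. It is algebraic by regularity, and defined over $\Q$ by uniqueness. Hence it splits $\xi$. If $k=0$, the monodromy is trivial, so the variation is locally constant. The unique lift of $1$ to $F^0$ is then horizontal and defined over $\Q$, and it splits $\xi$ if it is rational in the Betti realisation.
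\end{proof}

Whenever $F^0S=0$, an extension of $\Q$ by $S$ has a unique lift $s_F\in F^0$ of $1$. We call
\[
 \reg\xi=\Im(s_F)\in S_\R
\]
its \emph{regulator}. It is linear in $\xi$, functorial in $S$, and zero on split extensions.

\subsection{Real-analytic Eisenstein series}

Let $E_\tau=\C/(\Z\tau+\Z)$. We identify $H^1(E_\tau,\Z)$ with row vectors, the vector $(c,d)$ being Poincar\'e dual to $c\tau+d$. A pair $(\tau,g)\in\mathfrak H\times\GL_2(\Zh)$ determines level structures $v\mapsto vg$ on $E_\tau$, and the pairs $(\tau,g)$ and $(\gamma\tau,\gamma g)$ are isomorphic for $\gamma\in\SL_2(\Z)$. We also identify the local system $S^kH(k+1)$ with the rational forms of degree $k$ in $X,Y$, in such a way that $(X-\tau Y)^a(X-\overline\tau Y)^b$ has Hodge type $(-b-1,-a-1)$.

Let $\cF_k$ be the space of locally constant complex functions $\phi$ on the primitive vectors of $\Zh^2$ which satisfy $\phi(-v)=(-1)^k\phi(v)$, and which have mean zero if $k=0$. We put $\phi^g(v)=\phi(vg)$. For $k\ge1$, set
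\begin{equation}\label{eq:E}
\begin{aligned}
 \cE_\phi(\tau)&=\frac12\sum_{\gcd(c,d)=1}\frac{\phi(c,d)}{2i}\int_{\overline\tau}^{\tau}\frac{(X-zY)^k}{(cz+d)^{k+2}}\,dz\\
 &=\frac{y}{k+1}\sum_{a+b=k}e_{a,b}(\phi,\tau)\,(X-\tau Y)^a(X-\overline\tau Y)^b.
\end{aligned}
\end{equation}
The integrand has no residue, and the second expression follows from the substitution $w=(X-zY)/(cz+d)$. For $k=0$, let $\cE_\phi(\tau)$ be the value at $s=1$ of the analytic continuation of
\[
 \frac12\sum_{\gcd(c,d)=1}\phi(c,d)\frac{y^s}{|c\tau+d|^{2s}}.
\]
There is no pole because $\phi$ has mean zero. The function $\cE_\phi$ is harmonic, and it equals $\phi(0,1)y+O(1)$ as $y\to\infty$. In all weights,
\begin{equation}\label{eq:equivariance}
 \cE_{\phi^\gamma}(\gamma\tau)=\gamma\cdot\cE_\phi(\tau),\qquad\gamma\in\SL_2(\Z).
\end{equation}

\subsection{Regulators}

\begin{proposition}\label{prop:regulator}
Let $\M=\M_N$ and $\xi\in\Ext_0(S^kH(r))$. If $r\ne k+1$, then $[\xi]=0$. If $r=k+1$, there is a $\Q$-valued function $\phi\in\cF_k$ of level $N$, depending linearly on $\xi$, such that $\phi=0$ only if $[\xi]=0$, and
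\[
 \reg\xi(\tau,g)=\begin{cases}\cE_{\phi^g}(\tau)&k\ge1,\\ \cE_{\phi^g}(\tau)+C(\det g)&k=0,\end{cases}
\]
for some function $C$.
\end{proposition}

\begin{proof}
The variation is constant along the orbits of $\C^\times$, by the theorem of the fixed part, so it descends to the modular curve. By Zucker's theorem \cite{Zucker}, applied if necessary in a higher level, the Hodge types of $H^1(Y(N)(\C),S^kH)$ are $(k+1,0)$, $(0,k+1)$ and $(k+1,k+1)$. This proves the first assertion.

Let $r=k+1$. By Griffiths transversality and admissibility,
\[
 \nabla s_F=f(\tau,g)(X-\tau Y)^kd\tau,
\]
where $f$ is a holomorphic modular form of weight $k+2$ and level $N$. Let $a(g)$ be the constant term of $f(\,\cdot\,,g)$ at $i\infty$. The coefficient of $X^k$ is invariant under translations, and it sends the period of $[\xi]$ along $[\tau,\tau+N]$ to $Na(g)$. Hence $a(g)\in\Q$.

Since $\nabla s_F$ is algebraic and defined over $\Q$, so is the modular form $f$. Its $q$-expansions are therefore permuted by $\Gal(\Q(\mu_N)/\Q)$, which acts on the level structures of the Tate curve through the matrices $\left(\begin{smallmatrix}*&0\\0&1\end{smallmatrix}\right)$. It follows that $a$ is left invariant under $\left(\begin{smallmatrix}*&*\\0&1\end{smallmatrix}\right)$. Thus $a(g)=\phi((0,1)g)$ for a function $\phi$ of level $N$ and parity $k$. If $k=0$, the residue theorem shows that $\phi$ has mean zero.

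We have $d\reg\xi=\Im\nabla s_F$. For $k\ge1$, the form $f(\,\cdot\,,g)$ differs by a cusp form $f_0$ from $\frac12\sum\phi^g(c,d)(c\tau+d)^{-k-2}$. By \eqref{eq:E}, the function $\reg\xi-\cE_{\phi^g}$ is a $\Gamma(N)$-equivariant primitive of $\Im(f_0(\tau)(X-\tau Y)^kd\tau)$. The Eichler--Shimura isomorphism gives $f_0=0$. The primitive is then an invariant vector of $S^kH$, hence zero. For $k=0$, the same difference is a bounded harmonic function on each component of the modular curve, hence a constant.

Finally, if $\phi=0$, then $\reg\xi$ is locally constant. So $f=0$, the section $s_F$ is flat, and $[\xi]=0$.
\end{proof}

\subsection{Marked points}

On $\M_1^{(n)}$, let $\kappa_i\in\Ext_0(H(1))$ be the class of $H_1(E,\{O,P_i\})$.

\begin{proposition}\label{prop:level-one}
Let $\M=\M_1^{(n)}$. Then $\Ext_0(S)=0$, except in the following cases.
\begin{enumerate}[(i)]
\item $S=H(1)$. A basis of $\Ext_0(S)$ is $\kappa_1,\ldots,\kappa_n$.
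\item $S=S^kH(k+1)$ with $k\ge2$ even. The dimension is at most one, and the regulator of a non-zero class is a non-zero multiple of the series $\cE_{\mathbf 1}$ attached to the constant function $\mathbf 1$.
\item $S=\Q(r)$. Every class in $\Ext_0(S)$ is a constant variation.
\end{enumerate}
\end{proposition}

\begin{proof}
The fibre of $\M\to\M_1$ is the complement in $E^n$ of the divisors $P_i=P_j$ and $P_i=O$. Their classes are linearly independent, so the $H^1$ of the fibre is $H^{\oplus n}$. The restriction of $[\xi]$ to the fibres is an $\SL_2(\Z)$-invariant Hodge class in $H^{\oplus n}\otimes S$. Non-zero classes of this kind exist only for $S=H(1)$, and then the $\kappa_i$ restrict to a basis of them.

After subtracting a combination of the $\kappa_i$, we may thus assume that the monodromy along the fibres is trivial. The variation is then constant along the fibres, and descends to $\M_1(\C)$. The proof of Proposition \ref{prop:regulator} applies to it, because for $N=1$ that proof does not use the de Rham structure. The function $\phi$ is now constant, so it vanishes if $k$ is odd or zero. We conclude by Lemma \ref{lem:trivial}(ii).
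\end{proof}

\section{Non-vanishing of Eisenstein series}\label{sec:analytic}

\subsection{Lattice sums}

Let $\mathcal D=\{|x|\le\frac12,\ |\tau|\ge1\}$ be the standard fundamental domain, on which $y^2\ge3/4$ and $|c\tau+d|\ge1$ for $(c,d)\ne(0,0)$. A continuous integrable function $\Phi\ge0$ satisfies $\sum_{d\in\Z}\Phi(u_0+d)\le\int\Phi+\frac12\operatorname{Var}\Phi$. With $u=cx+d$ and $h=cy>0$, this gives
\begin{equation}\label{eq:rows}
\begin{gathered}
 \sum_d\frac{u^2}{(u^2+h^2)^3}\le\frac{\pi}{8h^3}+\frac{8}{27h^4},\qquad
 \sum_d\frac{1}{(u^2+h^2)^2}\le\frac{\pi}{2h^3}+\frac1{h^4},\\
 \sum_d\frac{|u|}{(u^2+h^2)^2}\le\frac1{h^2}+\frac1{h^3}.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:sums}
For $\tau\in\mathcal D$, we have
\[
 A(\tau)=\sum_{c\ge1}\sum_{d\in\Z}\frac{(cx+d)^2}{|c\tau+d|^6}<1,\qquad
 B(\tau)=\sum_{c\ge1}\sum_{d\in\Z}\frac1{|c\tau+d|^4}<3.
\]
If $y\ge\sqrt{15}/2$, then $B(\tau)<1$.
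\end{lemma}

\begin{proof}
We may assume that $0\le x\le\frac12$. Consider first $c=1$. Since $|\tau\pm1|^2\ge2(1\pm x)$, the terms with $d=0,\pm1$ contribute at most
\[
 x^2+\frac1{4(1-x^2)}\le\frac7{12}\quad\text{to }A,\qquad
 1+\frac1{4(1-x)^2}+\frac1{4(1+x)^2}\le\frac{19}9\quad\text{to }B.
\]
For $d=-2,2,-3,3,\ldots$, the number $|x+d|$ is at least $\frac32,2,\frac52,3,\ldots$. The function $u^2/(u^2+\frac34)^3$ decreases for $u\ge1$, and $\sum_{i\ge6}(i/2)^{-4}<0.032$. These terms therefore contribute less than
\[
 \frac1{12}+\frac{256}{6859}+\frac{25}{1372}+0.032<0.171\quad\text{to }A,\qquad
 \frac19+\frac{16}{361}+\frac1{49}+0.032<0.208\quad\text{to }B.
\]
By \eqref{eq:rows}, the rows $c\ge2$ contribute at most
\[
 \frac{\pi(\zeta(3)-1)}{8y^3}+\frac{8(\zeta(4)-1)}{27y^4}<0.166\quad\text{to }A,\qquad
 \frac{\pi(\zeta(3)-1)}{2y^3}+\frac{\zeta(4)-1}{y^4}<0.636\quad\text{to }B.
\]
Hence $A<0.93$ and $B<2.96$. If $y\ge\sqrt{15}/2$, then \eqref{eq:rows} gives $B\le\pi\zeta(3)/(2y^3)+\zeta(4)/y^4<0.34$.
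\end{proof}

\subsection{Normalised functions}

For $M\ge1$, let $\Gamma_M$ be the kernel of $\GL_2(\Zh)\to\GL_2(\Z/M)$, and fix a finite set $\Sigma_M$ of representatives for $\SL_2(\Z)/\Gamma(M)$, with $\Sigma_1=\{1\}$.

\begin{definition}
A function $\psi\in\cF_k$ is \emph{$M$-normalised} if $|\psi|\le1=\psi(0,1)$ and, for some character $\chi$,
\begin{equation}\label{eq:normalised}
 \psi(ac,\,bc+ud)=\chi(u)\psi(c,d)\qquad\text{for all }\begin{pmatrix}a&b\\0&u\end{pmatrix}\in\Gamma_M.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:normalise}
Let $\cN\subset\cF_k$ be a non-zero $\Gamma_M$-stable subspace. For some $\delta\in\Sigma_M$, the space $\cN^\delta$ contains an $M$-normalised function.
\end{lemma}

\begin{proof}
Take an eigenfunction $\phi\in\cN$ for the scalars in $\Gamma_M$, and a vector $v$ at which $|\phi|$ is largest. Write $v=(0,1)\delta g$ with $\delta\in\Sigma_M$ and $g\in\Gamma_M$. Now average $\phi^{\delta g}/\phi(v)$ over the stabiliser of $(0,1)$ in $\Gamma_M$. The result lies in $\cN^\delta$, since $\Gamma_M$ is a normal subgroup.
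\end{proof}

Let $\psi$ be $M$-normalised, and extend it by zero to non-primitive pairs of integers. For $c\ge1$, the value $\psi(c,d)$ depends only on $d$ modulo $Mc$, and we put
\[
 T_c(n)=\sum_{d\bmod Mc}\psi(c,d)e^{2\pi ind/Mc}.
\]

\begin{lemma}\label{lem:fourier}
For $n\ne0$, we have $|T_c(n)|\le Mc\sqrt{|n|/\varphi(c)}$, where $\varphi$ is Euler's function. If $k=0$, then
\[
 \cE_\psi(\tau)=y+C_\psi+\frac\pi M\sum_{n\ne0}e^{2\pi(inx-|n|y)/M}\sum_{c\ge1}\frac{T_c(n)}{c^2},\qquad
 C_\psi=\frac\pi M\lim_{s\to1^+}\sum_{c\ge1}\frac{T_c(0)}{c^{2s}}.
\]
\end{lemma}

\begin{proof}
The units $u$ modulo $Mc$ with $u\equiv1\bmod M$ form a group of order at least $\varphi(c)$. At most $|n|$ of them fix the class of $n$, and $|T_c(un)|=|T_c(n)|$ by \eqref{eq:normalised}. The bound follows, since $\sum_{n\bmod Mc}|T_c(n)|^2\le(Mc)^2$ by Parseval's identity.

For $s>1$, apply Poisson summation to each row of the series defining $\cE_\psi$. By the bound just proved, we may let $s\to1$ termwise in the non-constant modes, using that $y/(u^2+y^2)$ has Fourier transform $\nu\mapsto\pi e^{-2\pi|\nu|y}$. The whole series has a limit, so the constant mode has one too.
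\end{proof}

\subsection{The full group}

\begin{theorem}\label{thm:full}
Let $k\ge0$, and let $\cN\subset\cF_k$ be a non-zero $\GL_2(\Zh)$-stable subspace. If $j(\tau)\ne0$, then $\cE_\psi(\tau)\ne0$ for some $\psi\in\cN$.
\end{theorem}

\begin{proof}
By \eqref{eq:equivariance}, we may assume that $\tau\in\mathcal D$. Let $N$ be the least level of a non-zero element of $\cN$. By Lemma \ref{lem:normalise}, there is a $1$-normalised $\psi\in\cN$ of level $N$. Let $f$ be the conductor of its character $\chi$. If $u\equiv1\bmod c$, then $ud\in d+c\Zh$, so \eqref{eq:normalised} shows that $\psi(c,d)=0$ unless $f\mid c$.

For $k\ge1$, consider
\begin{equation}\label{eq:combination}
 2^{-k}\sum_{a+b=k}\binom ka e_{a,b}(\psi,\tau)=1+\sum_{c\ge1}\sum_{d}\psi(c,d)\frac{(cx+d)^k}{|c\tau+d|^{2k+2}}.
\end{equation}
If $k\ge2$, the double sum has absolute value at most $A(\tau)<1$. If $k=1$, then $\chi$ is odd, so that $f\ge3$ and $fy>2.5$. By \eqref{eq:rows}, the double sum is then at most $\zeta(2)(fy)^{-2}+\zeta(3)(fy)^{-3}<1$ in absolute value. In both cases, $\cE_\psi(\tau)\ne0$.

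Let $k=0$. For $f\mid c$ and $\gcd(c,d)=1$, we have $\psi(c,d)=\chi(d)\psi(c,1)$. Thus $T_c(n)$ is $\psi(c,1)$ times a Gauss sum, and the standard bound for imprimitive Gauss sums gives $|T_c(n)|\le\sqrt f\,\sigma_1(|n|)$ for $n\ne0$. By Lemma \ref{lem:fourier},
\[
 |\cE_\psi(\tau)-y-C_\psi|\le2\pi\zeta(2)\sum_{n\ge1}\sigma_1(n)e^{-\pi\sqrt3\,n}<0.05.
\]
As $y>0.86$, we are done if $|C_\psi|<0.8$. If $\chi\ne1$, then every $T_c(0)$ vanishes and $C_\psi=0$.

Assume that $\chi=1$. Then $\psi(c,d)$ depends only on $\gcd(c,N)$, and $N>1$ because $\psi$ has mean zero. By the minimality of $N$, the average of $\psi$ over $\Gamma_{N/p}$ vanishes for every prime $p\mid N$. These conditions force $\psi(c,d)=\prod_{p^m\|N}\psi_p(c)$, where
\[
 \psi_p(c)=\begin{cases}1&v_p(c)\ge m,\\ -1/p&v_p(c)=0,\ m=1,\\ -1/(p-1)&v_p(c)=m-1,\ m\ge2,\\ 0&v_p(c)<m-1.\end{cases}
\]
Hence $\sum_cT_c(0)c^{-2s}$ is obtained from $\sum_c\varphi(c)c^{-2s}=\zeta(2s-1)/\zeta(2s)$ by multiplying, for each $p^m\|N$, by
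\[
 p^{m-2-2s(m-1)}\,\frac{p^{2-2s}-1}{1-p^{-2s}}.
\]
Each of these factors vanishes at $s=1$. So $C_\psi=0$ unless $N=p^m$ is a prime power, in which case
\[
 C_\psi=-\frac6\pi\cdot\frac{p^{2-m}\log p}{p^2-1}.
\]
For $N\ge3$, its absolute value is at most $9\log3/(4\pi)<0.79$.

There remains $N=2$. The translates of $\psi$ span the two-dimensional irreducible representation of $\SL_2(\Z/2)$, and so do their Eisenstein series. The harmonic functions on $Y(2)$ with logarithmic growth are spanned by $1$, $\log|\lambda|$ and $\log|1-\lambda|$, where $\lambda$ is Legendre's function, and the last two span the only copy of this representation. If both vanish at $\tau$, then $\lambda(\tau)=e^{\pm\pi i/3}$ and $j(\tau)=0$.
\end{proof}

\subsection{Open subgroups}

Fix $M\ge1$. Let $\cN_k(\tau)$ be the space of $\phi\in\cF_k$ such that, for every $g\in\Gamma_M$, the restriction of $\cE_{\phi^g}$ to the orbit $\Gamma(M)\tau$ is zero if $k\ge1$, and constant if $k=0$. This space is $\Gamma_M$-stable, and $\cN_k(\tau)^\delta=\cN_k(\delta\tau)$ for $\delta\in\SL_2(\Z)$.

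\begin{theorem}\label{thm:open}
For every $\tau\in\mathfrak H$, the space $\bigoplus_{k\ge0}\cN_k(\tau)$ is finite-dimensional.
\end{theorem}

\begin{proof}
We first show that $\cN_k(\tau)=0$ for large $k$. Let $\delta\in\Sigma_M$, and let $\lambda$ run over the primitive vectors of the lattice $\Z\delta\tau+\Z$. Choose a form $Q$ in $z,\overline z$, of some degree $k_0$, with $Q(1)=1$ and $Q(1/\lambda)=0$ for the finitely many $\lambda\ne\pm1$ with $|\lambda|<2$. If $k>k_0$ and $\psi\in\cN_k(\delta\tau)$ is $M$-normalised, then a suitable combination of the $e_{a,b}(\psi,\delta\tau)$ gives
\[
 0=\frac12\sum_\lambda\psi(\lambda)\frac{Q(1/\lambda)}{\lambda^{k-k_0}|\lambda|^2}=1+O\Big(\sum_{|\lambda|\ge2}|\lambda|^{-k-2}\Big).
\]
The implied constant depends only on $Q$, so $k$ is bounded. Since $\Sigma_M$ is finite, Lemma \ref{lem:normalise} gives the claim.

Now fix $k$, and suppose that $\cN_k(\tau)$ is infinite-dimensional. Then no open subgroup of $\Gamma_M$ acts trivially on it. Hence there is a sequence of subgroups $J\subset\Gamma_M$ acting non-trivially, which is of one of two kinds: either $J=\GL_2(\Z_p)$ with $p\to\infty$, or $J=1+p^m{\rm M}_2(\Z_p)$ with $p$ fixed and $m\to\infty$. Each $J$ is normal in $\GL_2(\Zh)$. Apply Lemma \ref{lem:normalise} to the subspace of $\cN_k(\tau)$ on which the $J$-average vanishes. After passing to a subsequence, we obtain a fixed $\delta$ and $M$-normalised functions $\psi_J\in\cN_k(\delta\tau)$ with zero mean on every $J$-orbit.

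Fix a primitive pair of integers $(c,d)$ with $c\ge1$. We claim that $\psi_J(c,d)\to0$. For the first kind, and $p\nmid Mc$, equation \eqref{eq:normalised} with $u=1$ shows that $\psi_J$ is constant on the part of $(c,d)J$ where the first coordinate is a $p$-adic unit. This part has relative measure $p/(p+1)$, so $|\psi_J(c,d)|\le1/p$. For the second kind, and $m>v_p(Mc)$, the same equation shows that $\psi_J$ is constant on the whole orbit, hence zero there. This proves the claim.

If $k\ge1$, dominated convergence gives $e_{a,b}(\psi_J,\delta\tau)\to1$, whereas these numbers vanish. If $k=0$, Lemma \ref{lem:fourier} and dominated convergence give $\cE_{\psi_J}(z)-C_{\psi_J}\to\Im z$ for every $z\in\mathfrak H$. The left-hand side is constant on $\Gamma(M)\delta\tau$ and the right-hand side is not. In both cases we have a contradiction.
\end{proof}

\section{Galois groups of fibres}\label{sec:proofs}

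Let $\mathcal C$ be either $\cH(K')$, for a number field $K'$ over which $t$ is defined, or the category of mixed Hodge structures. For a simple object $S'$ of the Tannakian subcategory generated by $H_t$, let $\cK(S')$ be the kernel of the specialisation map
\begin{equation}\label{eq:sp}
 \bigoplus_S\Ext_0(S)\otimes\Hom_{\mathcal C}(S_t,S')\longrightarrow\Ext^1_{\mathcal C}(\Q,S'),\qquad\xi\otimes q\longmapsto q_*\xi_t.
\end{equation}
By Lemma \ref{lem:criterion}, the number of generators missing from the group of the fibre and $L$ is at most $\sum_{S'}\dim\cK(S')$. If $E$ has no complex multiplication, the $S_t$ are absolutely simple and pairwise non-isomorphic. In that case, $\cK(S_t)$ is just the space of $\xi\in\Ext_0(S)$ which split at $t$.

\subsection{Level one}

\begin{proof}[Proof of Theorem \ref{thm:one}(i)]
Take for $\mathcal C$ the category of mixed Hodge structures, and go through Proposition \ref{prop:level-one}. The class $\sum a_i\kappa_i$ specialises to $\sum a_iP_i$ in $\Ext^1(\Q,H_t(1))=E(\C)\otimes\Q$, which vanishes only if all the $a_i$ do. In case (ii), the regulator does not vanish at $t$, because $e_{k/2,k/2}(\mathbf 1,\tau)>0$. In case (iii), a class which splits at $t$ is zero by Lemma \ref{lem:trivial}, as $\M(\C)$ is connected. So every $\cK(S')$ vanishes.
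\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:one}(ii)]
By (i), we may assume that $\End(E)$ is an order of discriminant $D<0$ and class number greater than one. Then $|D|\ge15$. Put $K_0=\Q(\sqrt D)$. Enlarging the field of definition $K$ can only decrease $G_t$, so we assume that $K_0\subset K$. The Tannaka group of $H_t$ in $\mathcal C=\cH(K)$ is then the torus $K_0^\times$.

By the theory of complex multiplication, the embeddings $K\to\C$ which fix $K_0$ transform $E$ into the curves attached to all the ideal classes of the order. Let $\tau_0\in\mathcal D$ correspond to the principal class and $\tau_1\in\mathcal D$ to another class. A reduced form with leading coefficient $a$ gives a point with imaginary part $\sqrt{|D|}/2a$, and $a=1$ only for the principal form. Hence
\[
 y_0\ge\sqrt{15}/2,\qquad y_1\le y_0/2.
\]
We show that $\cK(S')=0$. By Proposition \ref{prop:level-one}, there are three cases.

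If $S'=H_t(1)$, the source of \eqref{eq:sp} is $\bigoplus K_0\kappa_i$. The map is injective because the $P_i$ are independent over $\End(E)$.

Suppose that $S'$ has Hodge types $(-a-1,-b-1)$ and $(-b-1,-a-1)$, with $a,b\ge0$ and $a\ne b$. Only $S=S^kH(k+1)$ with $k=a+b$ contributes, so a non-zero element of the source has the form $\xi\otimes q$. By Lemma \ref{lem:sums},
\[
 |e_{a,b}(\mathbf 1,\tau_0)-1|\le B(\tau_0)<1.
\]
The map $q$ is injective on the corresponding Hodge component. So the regulator of $q_*\xi_t$ is non-zero at the embedding which gives $\tau_0$.

Suppose finally that $S'=\Q(s)$. An element of the source has the form $\xi\otimes q+\eta$, where $\eta\in\Ext_0(\Q(s))$ is constant and the first term, which occurs only for $s\ge2$, has $\xi\in\Ext_0(S^{2s-2}H(2s-1))$. The map $q$ is a rational multiple of the pairing with the $(s-1)$th power of the class of $\sqrt D$ in $S^2H_t(1)\subset\End(H_t)$. At an embedding which fixes $K_0$ and gives the point $\tau$, this class is a fixed multiple of the complex structure of $E_\tau$, hence a fixed multiple of $(X-\tau Y)(X-\overline\tau Y)/y$. If $\xi\otimes q\ne0$, it follows from \eqref{eq:E} that the regulator of $q_*\xi_t$ at this embedding is
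\[
 C\,y^s\,e_{s-1,s-1}(\mathbf 1,\tau),
\]
where $C\ne0$ does not depend on the embedding. By Lemma \ref{lem:sums},
\[
 y_1^s\,e_{s-1,s-1}(\mathbf 1,\tau_1)\le y_1^s(1+B(\tau_1))<4y_1^s\le y_0^s<y_0^s\,e_{s-1,s-1}(\mathbf 1,\tau_0).
\]
On the other hand, the regulator of $\eta_t$ is the same at all embeddings. So $q_*\xi_t+\eta_t=0$ implies $\xi\otimes q=0$, and then $\eta=0$ by Lemma \ref{lem:trivial}.
\end{proof}

\begin{remark}\label{rmk:thirteen}
The last step fails for class number one. Let $\xi\in\Ext_0(S^4H(5))$ be the non-zero class given by the elliptic polylogarithm \cite{BL94,HM20}. Let $q$ be the pairing with the square of the class of $\sqrt D$, which does not depend on the sign of $\sqrt D$. All the conjugates of $E$ are isomorphic over $\C$, so the class of $q_*\xi_t$ in $\C/\Q(3)$ is the same at every embedding. Thus $q_*\xi_t=\eta_t$ for a constant extension $\eta$. If $V$ is the sum of $H$ and of the extensions $\xi$ and $\eta$, then $L$ is trivial and $q\xi-\eta$ is a non-zero homomorphism $U\to\mathbb G_a$ which vanishes on $G_t\cap U$. The $p$-adic form of this relation is visible in degree six of the Galois Lie algebra of $\pi_1(E\setminus O)$; see \cite[\S1.2]{Ishii}.
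\end{remark}

\subsection{Arbitrary level}

\begin{proof}[Proof of Theorem \ref{thm:N}]
Let $\mathcal C=\cH(K(E[N]))$, and let $\xi\in\Ext_0(S)$ split at $t$. Since $\M_N$ is connected, the conjugates of $t$ meet every component of $\M_N(\C)$. By Lemma \ref{lem:trivial}, $[\xi]=0$ therefore implies $\xi=0$. By Proposition \ref{prop:regulator}, we only need to consider $S=S^kH(k+1)$, and the map $\xi\mapsto\phi$ is injective on $\cK(S_t)$.

Let $t$ correspond to $(\tau,g_0)$. Its conjugates over $K$ correspond to the pairs $(\tau,g_0g)$, where $g$ lies in the image of Galois, and $\reg\xi$ vanishes at all of them.

Under the hypothesis of (i), we obtain $\cE_{\phi^g}(\tau)=0$ for every $g\in\GL_2(\Zh)$ if $k\ge1$. If $k=0$, we obtain $\cE_{\phi^g}(\tau)=-C(\det g)$. The sum of the $\phi^{\gamma g}$ over $\gamma\in\SL_2(\Z/N)$ is zero, because $\phi$ has mean zero, and so $C=0$. In both cases, Theorem \ref{thm:full} applied to the span of the $\phi^g$ gives $\phi=0$. This proves (i).

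In general, Serre's theorem provides an $M$, depending only on $E/K$, such that the image of Galois contains $\Gamma_M$. By \eqref{eq:equivariance} and Proposition \ref{prop:regulator}, we have $\phi^{g_0}\in\cN_k(\tau)$. As the functions $\phi$ are $\Q$-valued,
\begin{equation}\label{eq:bound}
 \sum_S\dim_\Q\cK(S_t)\le\sum_{k\ge0}\dim_\C\cN_k(\tau).
\end{equation}
The right-hand side depends neither on $N$ nor on $V$, and it is finite by Theorem \ref{thm:open}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exotic}]
Kummer extensions embed $\Eis^0_N$ in $\Ext_0(\Q(1))$. For $k\ge1$, realisation embeds $\Eis^k_N$ in $\Ext_0(S^kH(k+1))$, since an element of $\Eis^k_N$ is determined by its residues. A class whose specialisation vanishes lies in $\cK(S_t)$. We have just shown that these spaces vanish in case (i), and that they satisfy \eqref{eq:bound} in general.
\end{proof}

\appendix

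\section{Systems of realisations and Tannakian theory}\label{app}

\subsection{Systems of realisations}

Let $\M$ be a smooth connected $\Q$-scheme of finite type, not necessarily geometrically connected. An object of $\cH(\M)$ consists of:
\begin{itemize}
\item a vector bundle on $\M$ with a regular singular integrable connection and filtrations $W$ and $F$ by subbundles;
\item an admissible graded-polarisable variation of rational mixed Hodge structure on $\M(\C)$;
\item an isomorphism between the associated bifiltered analytic connections.
\end{itemize}
Morphisms are compatible pairs of morphisms. This is a Tannakian category over $\Q$, and each complex point gives a Betti fibre functor (cf.\ \cite{Brown}). An object of $\cH(K)=\cH(\operatorname{Spec}K)$ is thus a bifiltered $K$-vector space together with a mixed Hodge structure for \emph{every} embedding of $K$ in $\C$.

\subsection{A criterion for genericity}

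We return to the notation of \S\ref{par:setup} and of \eqref{eq:sp}. Let $G_{\mathcal C}$ be the Tannaka group of $V_t$ in $\mathcal C$, that is, $G_t$ or $\MT_t$. Its image $R$ in $\GL(H_t)$ is, in all our applications, either $\GL_2$ or a torus.

\begin{lemma}\label{lem:criterion}
If $\sum_{S'}\dim\cK(S')\le m$, then $G_{\mathcal C}$, $L$ and at most $m$ one-parameter subgroups of $U$ generate a group containing $U$. If moreover $R=\GL_2$, this group is $G$.
\end{lemma}

\begin{proof}
The $\GL(H_t)$-module $U^\ab$ is a sum of modules $S=S^kH(r)$ of negative weight, and
\[
 \Hom_{\GL(H_t)}(U^\ab,S)=H^1(G,S)\subset\Ext^1_{\cH(\M)}(\Q,S).
\]
By Lemma \ref{lem:trivial}(i), the image $\overline L$ of $L$ in $U^\ab$ lies in the $\Q(1)$-isotypic part, so it is a submodule. A class which kills $\overline L$ lies in $\Ext_0(S)$. Indeed, for $S=\Q(1)$ the monodromy along the loop is the residue of the algebraic form $\nabla s_F$ on the orbits of $\mathbb G_m$; this residue lies in the field of constants of $\M$, so it vanishes on all components of $\M(\C)$ if it vanishes on one. Consequently, $\Hom_R(U^\ab/\overline L,S')$ embeds in the source of \eqref{eq:sp}.

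Let $G'$ be the algebraic group generated by $G_{\mathcal C}$ and $L$, let $U'=G'\cap U$, and let $Q$ be the cokernel of $U'\to U^\ab$. An element of $\Hom_R(Q,S')$ can be written as $\sum\xi_i\otimes q_i$. The class $\sum q_{i*}\xi_i\in H^1(G',S')$ restricts to zero on $U'$. Since $G'/U'=R$ is reductive, this class vanishes, and so does its restriction to $G_{\mathcal C}$. Hence $\Hom_R(Q,S')\subset\cK(S')$.

The semisimple $R$-module $Q$ therefore has at most $m$ simple summands. Choose a non-zero vector in each, and lift it to a one-parameter subgroup of $U$. Together with $G'$, these generate a group whose intersection with $U$ surjects onto $U^\ab$. As $U$ is unipotent, this intersection is $U$.
\end{proof}

\subsection{Period torsors}

\begin{proof}[Proof of Corollary \ref{cor:lifting}]
On the Tannakian category generated by $V$, the tensor isomorphisms from the de Rham functor to the Betti fibre at $t$ form a $G$-torsor $\mathcal P$ over $\M'$. The chosen frames embed it as a closed subscheme of $\M'\times\GL_m$. By parallel transport, $(z,\Pi(z))\in\mathcal P(\C)$ for all $z$ near $t$.

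By definition, the relations between the entries of the motivic period matrix of $V_t$ are the equations of the analogous $G_t$-torsor over $K$, which is a closed subscheme of the fibre $\mathcal P_t$. Theorem \ref{thm:one}(i) gives $\MT_t=G_t=G$, so this subscheme is all of $\mathcal P_t$. Finally, the ideal of $\mathcal P_t$ is the image, under evaluation at $t$, of the ideal of $\mathcal P_K$ in $\mathcal O(\M'_K\times\GL_m)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).

\bibitem{Bass} H.~Bass, \emph{Generators and relations for cyclotomic units}, Nagoya Math. J. \textbf{27} (1966).

\bibitem{Beilinson} A.~Beilinson, \emph{Higher regulators of modular curves}, Contemp. Math. \textbf{55}, Part I (1986).

\bibitem{BL94} A.~Beilinson and A.~Levin, \emph{The elliptic polylogarithm}, in Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 2 (1994).

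\bibitem{BG} S.~Bloch and D.~Grayson, \emph{$K_2$ and $L$-functions of elliptic curves: computer calculations}, Contemp. Math. \textbf{55}, Part I (1986).

\bibitem{Brown} F.~Brown, \emph{Notes on motivic periods}, Commun. Number Theory Phys. \textbf{11} (2017).

\bibitem{BL11} F.~Brown and A.~Levin, \emph{Multiple elliptic polylogarithms}, arXiv:1110.6917.

\bibitem{Casselman} W.~Casselman, \emph{The restriction of a representation of $\GL_2(k)$ to $\GL_2(\mathfrak o)$}, Math. Ann. \textbf{206} (1973).

\bibitem{DG} P.~Deligne and A.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem{FM} T.~J.~Fonseca and N.~Matthes, \emph{Elliptic KZB connections via universal vector extensions}, arXiv preprint, January 2023.

\bibitem{HM05} R.~Hain and M.~Matsumoto, \emph{Galois actions on fundamental groups of curves and the cycle $C-C^-$}, J. Inst. Math. Jussieu \textbf{4} (2005).

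\bibitem{HM20} R.~Hain and M.~Matsumoto, \emph{Universal mixed elliptic motives}, J. Inst. Math. Jussieu \textbf{19} (2020).

\bibitem{Harris} M.~Harris, \emph{Kubert--Lang units and elliptic curves without complex multiplication}, Compositio Math. \textbf{41} (1980).

\bibitem{Hopper} E.~Hopper, \emph{The universal elliptic KZB connection in higher level}, arXiv preprint, 2021.

\bibitem{Ishii} S.~Ishii, \emph{On graded Lie algebras associated to once-punctured elliptic curves with complex multiplication}, arXiv:2602.00615.

\bibitem{KL} D.~Kubert and S.~Lang, \emph{Independence of modular units on Tate curves}, Math. Ann. \textbf{240} (1979).

\bibitem{Nakamura} H.~Nakamura, \emph{On exterior Galois representations associated with open elliptic curves}, J. Math. Sci. Univ. Tokyo \textbf{2} (1995).

\bibitem{RS} F.~K.~C.~Rankin and H.~P.~F.~Swinnerton-Dyer, \emph{On the zeros of Eisenstein series}, Bull. London Math. Soc. \textbf{2} (1970).

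\bibitem{Saito} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

\bibitem{SS} N.~Schappacher and A.~J.~Scholl, \emph{The boundary of the Eisenstein symbol}, Math. Ann. \textbf{290} (1991).

\bibitem{Serre} J.-P.~Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972).

\bibitem{SZ} J.~Steenbrink and S.~Zucker, \emph{Variation of mixed Hodge structure. I}, Invent. Math. \textbf{80} (1985).

\bibitem{Tsunogai} H.~Tsunogai, \emph{The stable derivation algebras for higher genera}, Israel J. Math. \textbf{136} (2003).

\bibitem{Zucker} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979).

\end{thebibliography}

\end{document}
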